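# Regularity and structure of manifolds with positive injectivity radius and no curvature bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study closed Riemannian $n$-manifolds with injectivity radius bounded below and volume bounded above, with no assumption on curvature. Along every Gromov–Hausdorff convergent sequence of such manifolds, the volume measures converge to the Hausdorff measure of the limit, and the limit has Euclidean tangent cones almost everywhere. Outside a set of arbitrarily small volume, each manifold is almost Euclidean below a uniform scale, and Gromov–Hausdorff closeness improves to $(1+\epsilon)$-bi-Lipschitz closeness. As applications, the eigenvalues of the Laplacian are continuous on this class, and lower scalar curvature bounds pass to smooth limits.

## 1. Introduction

This paper asks how much regularity a lower bound on the injectivity radius gives by itself. We show that several main conclusions of the non-collapsed theory of Ricci curvature hold with the injectivity radius in place of the curvature bound.

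### 1.1. Background on injectivity radius bounds

For $n\ge2$, let $\mathcal M=\mathcal M(n,\iota,V)$ be the class of closed connected Riemannian $n$-manifolds with
$$\operatorname{Injrad}(M)\ge\iota>0,\qquad \operatorname{Vol}(M)\le V.$$
By Croke's volume estimate [Cr], $\mathcal M$ is precompact in the Gromov–Hausdorff (GH) topology. Topological finiteness theorems for it were proved by Yamaguchi [Y] and by Grove–Petersen–Wu [GPW].

Much more is known once a curvature bound is added. Under a lower Ricci bound, Anderson–Cheeger [AC] proved $C^{0,\alpha}$-precompactness. Honda–Zhang [HZ] recently extended this to RCD spaces, showing that positive injectivity radius makes such a space a Riemannian manifold of class $W^{1,p}$. Both arguments begin with Laplacian comparison. Convergence of volume is known under a lower Ricci bound [Co, CC1] and under an upper sectional curvature bound [N].

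Without curvature, the closest results are the following two. Sormani–Wenger [SW] proved a theorem which implies that limits of $\mathcal M$ are rectifiable. Their hypotheses allow non-Euclidean tangent cones and loss of volume; see Section 2.3. Burago–Ivanov [BI1] proved the Hopf conjecture, that tori without conjugate points are flat.

### 1.2. Main regularity results

We consider three questions about $\mathcal M$.

- **(Q1)** Are its limit spaces infinitesimally Euclidean?
- **(Q2)** Is volume preserved in the limit?
- **(Q3)** What remains of the compactness theorems of [AC, HZ]?

The first theorem answers (Q1) and (Q2).

**Theorem 1.1 (Euclidean tangent cones and volume convergence).** *Let $M_i\in\mathcal M(n,\iota,V)$ converge to $X$ in the GH topology.*

1. *At $\mathcal H^n$-almost every point of $X$, every tangent cone is isometric to $\mathbb R^n$.*
2. *The volume measures of $M_i$ converge weakly to the Hausdorff measure $\mathcal H^n$ of $X$. In particular, $\operatorname{Vol}(M_i)\to\mathcal H^n(X)$.*

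Call a point $p\in M$ *$(\epsilon,r)$-regular* if, for all $0<s\le r$,
$$\mathsf d_{\rm GH}(B_s(p),B_s(0^n))\le\epsilon s,\qquad |\operatorname{Vol}B_s(p)-\omega_ns^n|\le\epsilon s^n.$$
The next theorem answers (Q3).

**Theorem 1.2 (Regularity and compactness off a set of small volume).** *For every $\epsilon>0$ there is $\delta=\delta(n,\iota,V,\epsilon)>0$ such that the following hold for all $M,M'\in\mathcal M(n,\iota,V)$.*

1. *All points of $M$ outside a set of volume at most $\epsilon$ are $(\epsilon,\delta)$-regular.*
2. *If $\mathsf d_{\rm GH}(M,M')<\delta$, then there are compact sets $G\subset M$ and $G'\subset M'$ whose complements have volume at most $\epsilon$, and a $(1+\epsilon)$-bi-Lipschitz bijection $G\to G'$.*

The exceptional sets cannot be omitted; see Section 2.3.

Item (1) contains the theorem of [BI1]. Given a torus without conjugate points, pass to the cover corresponding to $k\mathbb Z^n$ and scale distances by $1/k$. These manifolds lie in a single class $\mathcal M$. So the universal cover contains arbitrarily large balls that are arbitrarily close to Euclidean ones, and by periodicity it is flat. Our proof uses the main idea of [BI1], as explained below.

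### 1.3. Main results for smooth limits

**Theorem 1.3 (Spectrum and scalar curvature).** *Let $M_i\in\mathcal M(n,\iota,V)$ converge in the GH topology to a closed smooth Riemannian $n$-manifold $M$.*

1. *For every $k$, the eigenvalues of the Laplacian satisfy $\lambda_k(M_i)\to\lambda_k(M)$.*
2. *If $\kappa\in\mathbb R$ and $\operatorname{Scal}_{M_i}\ge\kappa$ for all $i$, then $\operatorname{Scal}_M\ge\kappa$.*

Under a lower Ricci bound, spectral convergence is due to Cheeger–Colding [CC2]. For $C^0$-convergence of metric tensors, item (2) is due to Gromov [G]; see also [Ba], and [MY] for convergence in measure. It fails for GH convergence in general [LT].

We do not determine whether the regular points of a singular limit have almost Euclidean neighborhoods at all scales, or whether spectral convergence holds for singular limits.

### 1.4. Strategy of the proof and organization of the paper

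Comparison geometry is replaced by three facts. Short geodesics minimize, the geodesic flow preserves the Liouville measure, and the derivative of a $1$-Lipschitz function has mean square at most $1/n$ on each unit tangent sphere. Burago and Ivanov combined these facts with John's ellipsoid. We use their argument to show that normed tangent cones are Euclidean.

Volume could still be lost in two ways. First, it could concentrate on an $\mathcal H^n$-null set. We show that the limit geodesics through almost every point span at least $n$ directions, and then apply a theorem of De Philippis–Rindler [DR]. That theorem was used for a similar purpose in [DMR].

Second, many almost flat sheets of $M_i$ could converge to one sheet of $X$. To exclude this, we show that every limit of *almost affine maps* is a branched covering. A degree argument then shows that the mean of the Jacobian is asymptotically the reciprocal of an integer. At a suitable point this holds at all scales at once, so the mean cannot move away from its infinitesimal value $\pm1$.

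Section 2 collects preliminaries. Sections 3 and 4 exclude the two kinds of volume loss. Section 5 proves Theorems 1.1 and 1.2, and Section 6 proves Theorem 1.3.

## 2. Preliminaries

### 2.1. Convergence and the Liouville measure

We realize each convergent sequence and its limit in one proper metric space $Z$. Functions $f_i$ converge *locally uniformly* to $f$ if $f_i(p_i)\to f(p)$ whenever $p_i\to p$. Subsequences are not relabelled.

Croke [Cr] proved an isoperimetric inequality, with a dimensional constant, in balls of radius at most $\operatorname{Injrad}/2$. It gives
$$\operatorname{Vol}B_r(p)\ge c_nr^n\qquad(r\le\operatorname{Injrad}/2).\tag{2.1}$$
With a partition of unity it also gives, uniformly on $\mathcal M$,
$$\|u\|_{L^{n/(n-1)}}\le C\|u\|_{W^{1,1}}.\tag{2.2}$$

Suppose that $(M_i,x_i)$ have injectivity radius bounded below and that $\limsup\operatorname{Vol}B_R(x_i)<\infty$ for all $R$. Then a subsequence converges in the pointed measured GH (pmGH) sense to a space $(Y,\mathfrak m)$. The measure $\mathfrak m$ inherits (2.1). So it has full support, and $\mathcal H^n\le C\mathfrak m$.

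**Lemma 2.1.** *In this situation, for each compact $K\subset Y$ there are continuous maps $h_i:K\to M_i$ converging uniformly to the inclusion.*

*Proof.* Since $\mathcal H^n(K)<\infty$, the set $K$ has covering dimension at most $n$. Take a finite open cover of small mesh $\delta$ and multiplicity at most $n+1$, and map $K$ to its nerve by a partition of unity. Send each vertex to a point of $M_i$ within $\delta$ of the corresponding open set. Extend over the skeleta by coning along minimizing geodesics. The composite moves points by at most $C(n)\delta$. ∎

Let $dv$ be the uniform probability measure on a unit tangent sphere $S_pM$, and let $\mu=dv\,d\mathrm{Vol}$. Write $\gamma_v$ for the geodesic with initial velocity $v$, $\varphi_t$ for the geodesic flow, and $\mathcal X$ for its generator. The flow preserves $\mu$. If $f$ is $1$-Lipschitz, then
$$\int_{S_pM}df(v)^2\,dv=\frac{|\nabla f|^2(p)}n\le\frac1n\quad\text{for a.e. }p.\tag{2.3}$$

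### 2.2. Tools from geometric measure theory

**Theorem 2.2 (Rectifiability [SW, K]).** *Let $X$ be a GH limit of manifolds in $\mathcal M$. Then $X$ is countably $\mathcal H^n$-rectifiable. Consequently $\mathcal H^n(B_r(x))/(\omega_nr^n)\to1$ for $\mathcal H^n$-a.e. $x$. Moreover, for every $\epsilon>0$, almost all of $X$ is covered by countably many compact sets, each $(1+\epsilon)$-bi-Lipschitz to a subset of an $n$-dimensional normed space.*

Rectifiability is proved in [SW] for limits of closed oriented manifolds with bounded volume and a uniform linear local contractibility function. In our case small balls are contractible. In the nonorientable case, $X$ is a Lipschitz image of a limit of the orientation covers. The two consequences are due to Kirchheim [K].

**Theorem 2.3 (De Philippis–Rindler [DR]).** *Let $A$ be a measure on $\mathbb R^n$ with values in $n\times n$ matrices, and suppose that $\operatorname{div}A$ is a measure. Then $\det(dA/d|A|)=0$ almost everywhere for the singular part of $|A|$.*

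The next lemma is a version of Allard's constancy lemma [A], with the proof used in [DR].

**Lemma 2.4 (Strong compactness).** *Let $\rho_i\ge0$ be bounded in $L^1(\mathbb R^n)$, and suppose that $\nabla\rho_i=\operatorname{div}A_i+b_i$. Assume that $A_i,b_i$ are measures with $\|A_i\|\to0$ and $\|b_i\|\le C$, and that all supports lie in a fixed ball. Then $\{\rho_i\}$ is precompact in $L^1$.*

*Proof.* Let $\Gamma$ be the fundamental solution of the Laplacian. Then $\rho_i=\nabla^2\Gamma*A_i+\nabla\Gamma*b_i$. A subsequence of the second term converges in $L^1_{\rm loc}$ to some $\rho$. The first term tends to zero in distributions. It also tends to zero in measure, by the weak $(1,1)$ estimate for singular integrals. Hence $\rho_i\to\rho$ in measure and $\int\rho_i\to\int\rho$. Since $\rho_i\ge0$, Scheffé's lemma applies. ∎

### 2.3. Motivating examples

**Cone points.** Take a closed flat surface with a cone point of angle greater than $2\pi$, and smooth it with nonpositive curvature in smaller and smaller discs. The resulting surfaces lie in one class $\mathcal M$, and their limit has a non-Euclidean tangent cone. Taking products with tori shows that exceptional sets are needed in every dimension.

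**Periodic metrics.** Let $g$ be a non-flat $\mathbb Z^n$-periodic metric. The metrics $g_{ab}(kx)\,dx^adx^b$ on the torus are uniformly bi-Lipschitz to a flat one, so [SW] applies. They converge to a flat Finsler torus, which need not be Riemannian. Its Hausdorff measure is strictly smaller than their common volume [BI2]. Thus the injectivity radius bound cannot be weakened to a contractibility bound.

## 3. Absolute continuity of limit measures

Let $M_i\in\mathcal M$ converge to $X$ inside a compact space $Z$, with $\operatorname{Vol}_i\rightharpoonup\mathfrak m$.

Through $v\mapsto\gamma_v$, regard the Liouville measure $\mu_i$ as a measure on the compact space of $1$-Lipschitz curves $\mathbb R\to Z$. A subsequence converges to a measure $\pi$. This measure is invariant under time translation, and its marginal at time $0$ is $\mathfrak m$. It is concentrated on curves in $X$ that are isometric on intervals of length $\iota$. Write $\pi=\int\pi_x\,d\mathfrak m(x)$ for its disintegration over $\gamma(0)$.

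Let $\{p_j\}$ be dense in $X$, and put $f_j=\mathsf d(p_j,\cdot)$. The metric speed of a Lipschitz curve in $X$ equals $\sup_j|(f_j\circ\gamma)'|$ at almost every time. By translation invariance, the derivatives $\dot\gamma_j=(f_j\circ\gamma)'(0)$ therefore exist for $\pi$-a.e. $\gamma$, and
$$\sup_j|\dot\gamma_j|=1.\tag{3.1}$$

For a Lipschitz function $\phi\ge0$ on $Z$, Jensen's inequality and (2.3) give
$$\int\phi(\gamma(0))\Big|\frac{f_j(\gamma(t))-f_j(\gamma(0))}t\Big|^2d\mu_i\le\frac1n\int(\phi+t\operatorname{Lip}\phi)\,d\mathrm{Vol}_i.$$
Letting $i\to\infty$ and then $t\to0$, we obtain
$$\int\dot\gamma_j^2\,d\pi_x\le\frac1n\quad\text{for all $j$ and $\mathfrak m$-a.e. }x.\tag{3.2}$$

**Proposition 3.1 (No concentration).** *We have $\mathfrak m\ll\mathcal H^n$.*

*Proof.* **Step 1.** *For $\mathfrak m$-a.e. $x$, the functions $\dot\gamma_j$ span a subspace of $L^2(\pi_x)$ of dimension at least $n$.*

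Suppose that the span has a finite orthonormal basis $Y_1,\dots,Y_k$. By (3.2) and Cauchy–Schwarz, $\dot\gamma_j^2\le\frac1n\sum_aY_a^2$ almost everywhere. Take the supremum over $j$ and integrate. By (3.1) we get $1\le k/n$.

**Step 2.** *Conclusion.*

Suppose that $\mathfrak m$ charges an $\mathcal H^n$-null set. By Step 1 there are a compact set $K$ with $\mathcal H^n(K)=0<\mathfrak m(K)$, a number $\delta>0$, and a map $F=(f_{j_1},\dots,f_{j_n})$ such that
$$Q(x):=\int(F\gamma)'(0)\otimes(F\gamma)'(0)\,d\pi_x\ \ge\ \delta I\qquad(x\in K).$$
For $\tau>0$ put
$$w_\tau(\gamma)=\frac{F\gamma(\tau)-F\gamma(0)}\tau,\qquad Q_\tau(x)=\int w_\tau\otimes(F\gamma)'(0)\,d\pi_x.$$
Then $Q_\tau\to Q$ in $L^1(\mathfrak m)$ as $\tau\to0$.

Translating time by $s$ changes $w_\tau$ by at most $C|s|/\tau$. Hence the invariance of $\pi$ gives
$$\Big|\int w_\tau\,(\zeta\circ F\gamma)'(0)\,d\pi\Big|\le\frac C\tau\|\zeta\|_\infty\qquad(\zeta\in C_c^1(\mathbb R^n)).$$
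That is, the divergence of $F_\sharp(Q_\tau\mathfrak m)$ is a measure.

The compact set $F(K)$ is Lebesgue null. By Theorem 2.3, the density of $F_\sharp(Q_\tau\mathfrak m)$ with respect to $F_\sharp\mathfrak m$ has zero determinant almost everywhere on $F(K)$. Letting $\tau\to0$, the same holds for $F_\sharp(Q\mathfrak m)$. This contradicts $F_\sharp(Q\mathfrak m)\ge\delta I\,F_\sharp(\mathfrak m|_K)$. ∎

## 4. Almost affine maps and multiplicity one

**Definition 4.1 (Almost affine sequence).** Let $(M_i,x_i)$ be closed pointed $n$-manifolds. Let $F_i:M_i\to\mathbb R^n$ and $w_i:SM_i\to\mathbb R^n$ be Lipschitz maps, and put
$$e_i(p)=\int_{S_pM_i}\Big(\big||dF_i(v)|-1\big|+|dF_i(v)-w_i(v)|\Big)dv.$$
The sequence is *almost affine* if the following hold.

1. $\operatorname{Injrad}(M_i)\to\infty$, and $\limsup\operatorname{Vol}B_R(x_i)<\infty$ for all $R$.
2. $|F_i(x_i)|$, $\operatorname{Lip}F_i$, $|w_i|$ and $|\mathcal Xw_i|$ are uniformly bounded.
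3. $\int_{B_R(x_i)}e_i\to0$ for all $R$.

We orient the ball of radius $\operatorname{Injrad}(M_i)$ about $x_i$. A quadratic form is controlled by its $L^1$-norm on the sphere, so $|dF_i^TdF_i-I|\le Ce_i$. Therefore
$$\big||\det dF_i|-1\big|+\Big|I-n\int_{S_pM_i}w_i(v)\otimes dF_i(v)\,dv\Big|\le Ce_i.\tag{4.1}$$

Pass to a subsequence such that $(M_i,\operatorname{Vol}_i)\to(Y,\mathfrak m)$, such that $F_i\to F$ locally uniformly, and such that
$$\det(dF_i)\operatorname{Vol}_i\rightharpoonup\mathfrak s.$$
Note that $|\mathfrak s|\le\mathfrak m$. Our goal is to prove $\mathfrak s=\pm\mathfrak m$.

### 4.1. The limit is a branched covering

For $\phi\in\operatorname{Lip}_c(Z)$ put $\Lambda_i\phi(z)=\sum_{p\in F_i^{-1}(z)}\phi(p)$. By the area formula, $\Lambda_i\phi\,dz=(F_i)_\sharp(\phi|\det dF_i|\operatorname{Vol}_i)$.

**Proposition 4.2.** *There is a function $N:Y\to\{1,2,\dots\}$ such that*
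$$\nu_z=\sum_{y\in F^{-1}(z)}N(y)\delta_y$$
*is a Radon measure depending vaguely continuously on $z\in\mathbb R^n$, and $\mathfrak m=\int\nu_z\,dz$. For every $\phi\in\operatorname{Lip}_c(Z)$, the functions $\Lambda_i\phi$ converge in $L^1$ to $\Lambda\phi(z)=\int\phi\,d\nu_z$.*

*Proof.* We may assume $\phi\ge0$. For $\zeta\in C^1_c(\mathbb R^n)$, the invariance of $\mu_i$ gives $\int\mathcal X(\phi\,\zeta(F_i)\,w_i)\,d\mu_i=0$. This reads
$$\int\phi\,w_i\,\langle\nabla\zeta(F_i),dF_i(v)\rangle\,d\mu_i=-\int\zeta(F_i)\big(d\phi(v)\,w_i+\phi\,\mathcal Xw_i\big)\,d\mu_i.$$
By (4.1) it follows that $\nabla\Lambda_i\phi=\operatorname{div}A_i+b_i$, where
$$\|A_i\|\le C\int\phi\,e_i,\qquad|b_i|\le C_\phi\,(F_i)_\sharp(\operatorname{Vol}_i|_{\operatorname{supp}\phi}).$$
By Lemma 2.4, $\Lambda_i\phi$ converges in $L^1$. Its limit $\Lambda\phi$ is the density of $F_\sharp(\phi\mathfrak m)$.

In the limit, $|\nabla\Lambda\phi|\le C_\phi\Lambda\psi$ whenever $0\le\psi\in\operatorname{Lip}_c(Z)$ equals $1$ on $\operatorname{supp}\phi$. Apply the Sobolev embedding finitely many times, with nested cutoffs. This shows that every $\Lambda\phi$ is bounded, and then that every $\Lambda\phi$ is Lipschitz. So $\phi\mapsto\Lambda\phi(z)$ defines a Radon measure $\nu_z$, which is continuous in $z$ and supported on $F^{-1}(z)$.

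Along a subsequence, for a.e. $z$, the measure $\nu_z$ is the vague limit of the counting measures on $F_i^{-1}(z)$. It is therefore integer valued. By continuity, this holds for all $z$.

Set $N(y)=\nu_{F(y)}(\{y\})$. The set $\{N\ge1\}$ has full $\mathfrak m$-measure, and it is closed by the continuity of $\nu_z$. Since $\mathfrak m$ has full support, this set is all of $Y$. ∎

In particular, the fibers of $F$ are discrete. Given $y\in Y$, choose $r$ so small that $\bar B_r(y)$ contains no other point of its fiber. Then choose an open ball $D$ about $F(y)$ whose closure misses $F(\{\mathsf d(y,\cdot)=r\})$. We call $W=B_r(y)\cap F^{-1}(D)$ a *normal neighborhood* of $y$.

By continuity, $\nu_z(W)=N(y)$ for all $z\in D$. Hence $F(W)=D$, and $F$ is an open map.

For large $i$, the restriction of $F_i$ to $M_i\cap B_r(y)$ has a degree over $D$. The push-forward of $\det(dF_i)\operatorname{Vol}_i$ by this restriction equals the degree times $\mathcal L^n$ on $D$. So the degree is eventually a constant, which we call $\deg(y)$, and
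$$F_\sharp(\mathfrak m|_W)=N(y)\,\mathcal L^n|_D,\qquad F_\sharp(\mathfrak s|_W)=\deg(y)\,\mathcal L^n|_D.\tag{4.2}$$
Consequently, for each $z\in D$, the numbers $N(y)$ and $\deg(y)$ are the sums of $N$ and $\deg$ over $W\cap F^{-1}(z)$.

Call $y$ *simple* if $F$ is injective near $y$. Then $F$ is a homeomorphism near $y$, and $N$ is constant there. If $z\in D$ has the largest possible number of preimages in $W$, then all of these preimages are simple, because $F$ is open.

### 4.2. Quantization of the mean Jacobian

The next proof uses the transfer of a ramified covering, in the sense of Smith [Sm].

**Proposition 4.3.** *There is an integer $c\ne0$ such that $\mathfrak m=c\,\mathfrak s$, and $N=|c|$ at every simple point.*

*Proof.* **Step 1.** *At simple points $\deg=\pm1$, and $N\deg$ has the same value $c$ at all of them.*

Let $y_0,y_1$ be simple. Let $s_j:\bar D_j\to Y$ be local inverses of $F$ at $y_j$, along which $N$ is constant. Fix $\rho>0$ with $B_{4\rho}(y_j)\subset s_j(D_j)$. Let $K$ be a closed ball about $y_0$, much larger than all these sets, and let $h_i:K\to M_i$ be given by Lemma 2.1. Fix a large $i$.

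Choose $p_0,p_1\in M_i$ close to $y_0,y_1$. Join them by a minimizing geodesic $p_t$ carrying a parallel oriented orthonormal frame. Normal coordinates define maps $\Phi_t:M_i\to S^n$ that collapse the complement of $B_\rho(p_t)$ to a base point.

Let $SP^\infty(S^n)$ be the infinite symmetric product, with the base point as zero. Define
$$\Xi_t(z)=\sum_{y\in K\cap F^{-1}(z)}N(y)\,\Phi_t(h_i(y))\ \in SP^\infty(S^n).$$
The summands vanish near the boundary of $K$. So $\Xi$ is continuous in $(t,z)$ by Proposition 4.2, and it vanishes for $z\notin F(K)$. It thus defines a class in $\pi_n(SP^\infty(S^n))$ that is independent of $t$. By the Dold–Thom theorem [DT], this group is $\mathbb Z$, generated by the inclusion of $S^n$. Pointwise addition induces the group law.

For $j=0,1$, the map $\Xi_j$ equals $N(y_j)\cdot(\Phi_j\circ h_i\circ s_j)$ on $D_j$ and vanishes elsewhere. Its class is $N(y_j)\,d_j$, where $d_j$ is the degree of $h_i\circ s_j$ over $p_j$.

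The map $F_i\circ h_i\circ s_j$ is uniformly close to the identity, so it has degree one over $F(y_j)$. All preimages of $F(y_j)$ under $F_i$ near $y_j$ lie in $B_\rho(p_j)$, and this ball misses $h_is_j(\partial D_j)$. The product formula for degrees gives $\deg(y_j)\,d_j=1$. Thus $d_j=\deg(y_j)=\pm1$, and Step 1 follows.

**Step 2.** *Conclusion.*

We have $N=c\deg$ at simple points. Summing over a local fiber consisting of simple points gives $N=c\deg$ everywhere.

Write $\mathfrak m-c\,\mathfrak s=\beta\,\mathfrak m$. By (4.2), for a.e. $z$ we have $\int_W\beta\,d\nu_z=0$ for every $W$ in a countable base of normal neighborhoods. Since the fibers are discrete, $\beta=0$ almost everywhere. ∎

### 4.3. Multiplicity one

**Theorem 4.4 (Multiplicity one).** *For every almost affine sequence, $|c|=1$.*

*Proof.* Let $\phi_{p,r}=(1-\mathsf d(p,\cdot)/r)_+$, and put
$$\sigma_i(p,r)=\Big|\int\phi_{p,r}\det dF_i\Big|\Big/\int\phi_{p,r}.$$
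This is continuous in $r$. By Proposition 4.3,
$$\sigma_i(p_i,r_i)\to1/|c|\quad\text{if $\mathsf d(p_i,x_i)$ is bounded and }r_i\to r>0.\tag{4.3}$$

**Step 1.** *Choice of a point that is good at all scales.*

Choose $\epsilon_i\to0^+$ with $\int_{B_2(x_i)}e_i\le\epsilon_i^2$. For $L>1$, consider the points $p\in B_1(x_i)$ such that
$$\operatorname{Vol}B_r(p)\le Lr^n,\qquad\int_{B_r(p)}e_i\le\epsilon_ir^n\qquad(0<r\le1).\tag{4.4}$$
By the $5r$-covering lemma, the other points of $B_1(x_i)$ are covered by balls with $\sum r_k^n\le C(L^{-1}+\epsilon_i)$. So their image under $F_i$ has measure at most $C(L^{-1}+\epsilon_i)$.

On the other hand, $\liminf\mathcal L^n(F_i(B_1(x_i)))>0$, by the $L^1$-convergence in Proposition 4.2. Thus, for a fixed large $L$ and all large $i$, the points satisfying (4.4) have positive volume. Among them choose a Lebesgue point $p_i$ of $\det dF_i$. By (4.1) and (4.4),
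$$\lim_{r\to0}\sigma_i(p_i,r)=1+O(\epsilon_i).$$

**Step 2.** *Continuity in the scale.*

Suppose that $|c|\ge2$. By (4.3) and continuity, there are $r_i\in(0,1)$ with $\sigma_i(p_i,r_i)=3/4$. Again by (4.3), $r_i\to0$.

Multiply distances by $r_i^{-1}$, take $p_i$ as base point, replace $F_i$ by $r_i^{-1}(F_i-F_i(p_i))$, and keep $w_i$. The function $e_i$ is unchanged, and $\mathcal Xw_i$ is multiplied by $r_i$. By (4.4), the new sequence is almost affine. Applying (4.3) to it shows that $3/4$ is the reciprocal of an integer, which is false. ∎

## 5. Euclidean tangent cones and proof of the main regularity results

### 5.1. Limits that are normed spaces

The first two steps below are a local version of the argument of [BI1].

**Proposition 5.1 (Rigidity).** *Let $(M_i,x_i)$ be closed $n$-manifolds satisfying (1) of Definition 4.1. Suppose that they converge in the pointed GH sense to an $n$-dimensional normed space $(E,\|\cdot\|,0)$. Then $E$ is Euclidean and $\operatorname{Vol}_i\rightharpoonup\mathcal L^n$. Moreover, there is an almost affine sequence $F_i$ converging to the identity of $E$.*

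*Proof.* By John's theorem [J], there are a Euclidean norm $|\cdot|\ge\|\cdot\|$ on $E$, unit vectors $\xi_\alpha$ for $|\cdot|$, and weights $\lambda_\alpha>0$ with
$$|\langle\xi_\alpha,\cdot\rangle|\le\|\cdot\|,\qquad\sum\lambda_\alpha\,\xi_\alpha\otimes\xi_\alpha=I,\qquad\sum\lambda_\alpha=n.$$
Extend each $\langle\xi_\alpha,\cdot\rangle$ to a $1$-Lipschitz function $f_\alpha$ on $Z$. The map $\sum\lambda_\alpha f_\alpha\xi_\alpha$ is the identity on $E$. Let $F_i$ be its restriction to $M_i$. Since $|\sum\lambda_\alpha a_\alpha\xi_\alpha|^2\le\sum\lambda_\alpha a_\alpha^2$ for all real $a_\alpha$, inequality (2.3) yields
$$\int_{S_pM_i}|dF_i(v)|^2\,dv\le1.\tag{5.1}$$

Put $w_{i,\tau}(v)=(F_i\gamma_v(\tau)-F_i\gamma_v(0))/\tau$. Geodesics of length $\tau$ minimize for large $i$. So for fixed $\tau$, locally uniformly,
$$|w_{i,\tau}|\ge\|w_{i,\tau}\|\to1.\tag{5.2}$$

**Step 1.** *Both $|dF_i(v)|$ and $\|dF_i(v)\|$ tend to $1$ in $L^1_{\rm loc}(\mu_i)$.*

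Fix $0\le\phi\in\operatorname{Lip}_c(Z)$ and $\tau\le1$. With $a=dF_i(\varphi_tv)$ and $w=w_{i,\tau}(v)$, integrate the identity
$$|a-w|^2+(|w|^2-1)=(|a|^2-1)-2\langle a-w,w\rangle$$
over $SM_i\times[0,\tau]$ against $\tau^{-1}\phi(\gamma_v(t))\,d\mu_i\,dt$.

The first term on the right has nonpositive integral, by (5.1) and the invariance of $\mu_i$. The second has integral $O(\tau)$, because its integral vanishes when $\phi(\gamma_v(t))$ is replaced by $\phi(\gamma_v(0))$. Using (5.2), we conclude that
$$\limsup_{i\to\infty}\int\phi\,\Big(\big||dF_i(v)|-1\big|+\big|\|dF_i(v)\|-1\big|\Big)d\mu_i\le C\sqrt\tau.$$
Now let $\tau\to0$.

**Step 2.** *$E$ is Euclidean.*

By Step 1 and (2.1), we can choose points at which $dF_i$ converges, in orthonormal frames, to a linear map $L$ with $|Lv|=\|Lv\|=1$ for all unit vectors $v$. Hence $\|\cdot\|=|\cdot|$.

**Step 3.** *Conclusion.*

Put $w_i=w_{i,1}$, so that $|\mathcal Xw_i|\le2\operatorname{Lip}F_i$. By Steps 1 and 2,
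$$\int_0^1|dF_i(\varphi_tv)-w_i(v)|^2dt=\int_0^1|dF_i(\varphi_tv)|^2dt-|w_i(v)|^2\to0\quad\text{in }L^1_{\rm loc}(\mu_i).$$
Geodesics of $M_i$ subconverge to straight lines. So $w_i\circ\varphi_t-w_i\to0$ locally uniformly for $t\in[0,1]$. By the invariance of $\mu_i$, it follows that $dF_i-w_i\to0$ in $L^1_{\rm loc}(\mu_i)$.

The sequence is therefore almost affine. Its limit map is the identity, so every point is simple. Proposition 4.3 and Theorem 4.4 give $N\equiv1$. Thus every subsequential limit of $\operatorname{Vol}_i$ equals $\mathcal L^n$. ∎

**Proposition 5.2 (Regularity at all smaller scales).** *In the setting of Proposition 5.1, there are $\eta_i\to0$ and compact sets $G_i\subset\bar B_1(x_i)$ such that:*

1. *$\operatorname{Vol}(B_1(x_i)\setminus G_i)+\mathcal L^n(B_1(0)\setminus F_i(G_i))\le\eta_i$;*
2. *every point of $G_i$ is $(\eta_i,1)$-regular;*
3. *$F_i|_{G_i}$ is $(1+\eta_i)$-bi-Lipschitz.*

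*Proof.* Let $m_i(z)=\#(F_i^{-1}(z)\cap B_{10}(x_i))$. By Propositions 4.2 and 5.1,
$$m_i\to1\quad\text{in }L^1(B_9(0)).\tag{5.3}$$
So the measure $\beta_i=|m_i-1|\,\mathcal L^n+(F_i)_\sharp(e_i\operatorname{Vol}_i|_{B_{10}(x_i)})$ on $B_9(0)$ has mass at most $\epsilon_i^2$, for some $\epsilon_i\to0^+$. By (4.1),
$$\big|(F_i)_\sharp(\operatorname{Vol}_i|_{B_{10}(x_i)})-\mathcal L^n\big|\le C\beta_i\quad\text{on }B_9(0).\tag{5.4}$$

Let $G_i$ be the set of $p\in\bar B_1(x_i)$ such that $\beta_i(B_r(F_i(p)))\le\epsilon_ir^n$ for all $r\le1$. The Euclidean maximal inequality and (5.4) give (1).

Items (2) and (3) follow by contradiction from the next claim. For (3), take $r_i$ to be the distance between two offending points.

**Claim.** *Let $p_i\in G_i$ and $0<r_i\le2$. Then a subsequence of $(r_i^{-1}M_i,p_i)$ converges in the pmGH sense to $(\mathbb R^n,\mathcal L^n)$, and the maps $r_i^{-1}(F_i-F_i(p_i))$ converge to an isometry.*

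By Proposition 5.1 we may assume $r_i\to0$. We keep the same notation for the rescaled objects. By (5.4) and the definition of $G_i$, the rescaled sequence is almost affine. Its limit $F:Y\to\mathbb R^n$ satisfies $F_\sharp\mathfrak m\le\mathcal L^n$. By Proposition 4.2, $\nu_z(Y)\le1$ for all $z$. Thus $F$ is injective and $N\equiv1$.

After rescaling, $|\mathcal Xw_i|\le Cr_i\to0$. Hence, for each $T>0$,
$$\int_0^T|dF_i(\varphi_tv)-dF_i(v)|\,dt\to0\quad\text{in }L^1_{\rm loc}(\mu_i).$$
Fix $y\in Y$ and a unit vector $\xi\in\mathbb R^n$. Using (2.1) and $e_i\to0$ in $L^1_{\rm loc}$, we can choose unit vectors $v_i$ with foot points tending to $y$, such that $dF_i(v_i)\to\xi$ and the integral above tends to zero.

The geodesics $\gamma_{v_i}|_{[0,T]}$ minimize. So their endpoints subconverge to a point $y'$ with
$$\mathsf d(y,y')=T,\qquad F(y')=F(y)+T\xi.$$
Since $F$ is injective, it is a surjective isometry. As $N\equiv1$, we also have $F_\sharp\mathfrak m=\mathcal L^n$. ∎

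### 5.2. Proof of Theorem 1.1

Let $\mathfrak m$ be a subsequential limit of the volume measures. By Proposition 3.1, $\mathfrak m=\theta\,\mathcal H^n$ for some function $\theta$. By Theorem 2.2 and the Lebesgue differentiation theorem,
$$\mathfrak m(B_r(x))/(\omega_nr^n)\to\theta(x)<\infty\quad\text{for a.e. }x.$$

Let $A$ be one of the compact sets in Theorem 2.2. For a.e. $x\in A$, we have $\mathfrak m(B_r(x)\setminus A)=o(r^n)$, and the image of $x$ is a density point of the image of $A$. By (2.1), $A$ is then $o(r)$-dense in $B_r(x)$. So each tangent cone at $x$ is $(1+\epsilon)$-bi-Lipschitz to an $n$-dimensional normed space. Letting $\epsilon\to0$, we see that at almost every point all tangent cones are $n$-dimensional normed spaces.

Fix a point $x$ with all these properties, and a tangent cone $E=\lim(r_l^{-1}X,x)$. Choose $i_l\to\infty$ so fast that $r_l^{-1}M_{i_l}$ converges to $E$ and the volume of its $R$-ball tends to $\theta(x)\omega_nR^n$ for every $R$. By Proposition 5.1, $E$ is Euclidean and $\theta(x)=1$.

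Thus $\mathfrak m=\mathcal H^n$ for every subsequence, and the whole sequence converges. ∎

### 5.3. Proof of Theorem 1.2

Suppose that the theorem fails for some $\epsilon$. By precompactness, there are counterexamples $M_i,M_i'$ for $\delta=1/i$ that converge to the same space $X$ inside a compact space $Z$. For item (1) we take $M_i'=M_i$.

Fix a small $\eta>0$. Let $x\in X$ be a point of density one at which all tangent cones are Euclidean, and let $B^*$ be the closed ball of radius $(1-\eta)r$ about $x$ in $Z$. We claim that for all small $r$, and all $i$ large depending on $r$, there are a compact set $G_i\subset M_i\cap B^*$ and a map $T_i:G_i\to M_i'$ such that:

- $\operatorname{Vol}((M_i\cap B^*)\setminus G_i)\le\eta r^n$;
- the points of $G_i$ are $(\eta,r)$-regular;
- $T_i$ is $(1+\eta)$-bi-Lipschitz and moves points of $Z$ by at most $\eta^2r$.

Otherwise, the claim fails along some $r_l\to0$ and arbitrarily large indices $i_l$. We may choose these so that both rescaled sequences converge to the tangent cone at $x$, with locally bounded volumes. Propositions 5.1 and 5.2 provide sets and maps $F_l,F_l'$ for the two sequences, converging to the identity of this cone. Then $(F_l')^{-1}\circ F_l$, restricted to its natural domain in $B^*$, has the three properties. This contradiction proves the claim.

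By Theorem 1.1 and Vitali's covering theorem, finitely many disjoint closed balls $\bar B_{r_k}(x_k)\subset X$ of this kind cover all of $X$ except measure $\eta$. Since the centers have density one, we may also arrange that $\sum r_k^n\le C$ and that the balls of radii $(1-\eta)r_k$ cover all of $X$ except measure $C\eta$.

Let $G$ be the union of the corresponding sets $G_i$, and let $T$ be the union of the maps. For large $i$, Theorem 1.1 gives $\operatorname{Vol}(M_i\setminus G)\le C\eta$. Every point of $G$ is $(\eta,\min_kr_k)$-regular.

Since $X$ is a geodesic space, the $k$-th and $l$-th pieces of $G$ are at distance at least $\eta(r_k+r_l)$. Hence $T$ is $(1+C\eta)$-bi-Lipschitz on $G$. Finally, $\operatorname{Vol}(M_i')-\operatorname{Vol}(M_i)\to0$, so $\operatorname{Vol}(M_i'\setminus T(G))\le C\eta$. For small $\eta$ and large $i$, this contradicts the choice of $M_i,M_i'$. ∎

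## 6. Convergence of spectra and of scalar curvature bounds

### 6.1. Sobolev functions

Let $M_i\in\mathcal M$ converge to $X$. We say that $u_i\to u$ *strongly in $L^2$* if $\|u_i-f\|_{L^2(M_i)}\to\|u-f\|_{L^2(X)}$ for all $f\in C(Z)$.

**Proposition 6.1 (Rellich compactness).** *A sequence $u_i$ that is bounded in $W^{1,2}(M_i)$ has a subsequence converging strongly in $L^2$.*

*Proof.* By (2.2), the functions $u_i^2$ are uniformly integrable. Put $\hat u_i=\arctan u_i$, and pass to weak limits
$$(\mathrm{id},\hat u_i)_\sharp\operatorname{Vol}_i\rightharpoonup\int\delta_x\otimes\alpha_x\,d\mathcal H^n(x),\qquad|\nabla\hat u_i|\operatorname{Vol}_i\rightharpoonup\lambda.$$
It suffices to prove that the variance of $\alpha_x$ vanishes almost everywhere.

Almost every $x$ has density one and Euclidean tangent cones, is a Lebesgue point of the variance, and satisfies $\lambda(B_r(x))=O(r^n)$. Blow up at such a point along a fast diagonal sequence, without rescaling the values of $\hat u_i$. We obtain a sequence as in Proposition 5.1 with $\int_{B_{10}(x_i)}|\nabla\hat u_i|\to0$. It remains to show that a subsequence of $\hat u_i$ converges in measure on $B_1(x_i)$ to a constant.

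Define
$$U_i(z)=\sum_{p\in F_i^{-1}(z)\cap B_{10}(x_i)}\operatorname{sign}(\det dF_i(p))\,\hat u_i(p).$$
For $\zeta\in C_c^1(B_9(0))$, Stokes' theorem gives
$$\int U_i\,\partial_1\zeta=\int\hat u_i\,d(\zeta\circ F_i)\wedge dF_i^2\wedge\dots\wedge dF_i^n=-\int\zeta(F_i)\,d\hat u_i\wedge dF_i^2\wedge\dots\wedge dF_i^n.$$
The other derivatives are treated in the same way. So the total variation of $U_i$ on $B_9(0)$ tends to zero. By the Euclidean Poincaré inequality, a subsequence of $U_i$ converges in $L^1$ to a constant.

At almost every $z$ with $m_i(z)=1$, the sign in the definition of $U_i$ equals the degree of $F_i$, which does not depend on $z$. The assertion now follows from (5.3) and (5.4). ∎

**Proposition 6.2 (Convergence of energy).** *Suppose that $X=M$ is a smooth Riemannian manifold.*

1. *If $u_i\to u$ strongly in $L^2$, then $\int_M|\nabla u|^2\le\liminf\int_{M_i}|\nabla u_i|^2$.*
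2. *Every $f\in C^\infty(M)$ is a uniform limit of functions $f_i\in C^\infty(M_i)$ such that $\limsup|\nabla f_i|(p_i)\le|\nabla f|(p)$ whenever $p_i\to p$.*

*Proof.* (1) The measure $\pi$ of Section 3 is now a flow-invariant measure on $SM$. The tensor $\int v\otimes v\,d\pi_x$ has trace one. By (3.2), it is at most $1/n$ on a dense set of unit covectors. So it equals $I/n$.

Let $\mathcal E$ be the right-hand side of (1). On $M_i$, Jensen's inequality and (2.3) give
$$\int|u_i(\gamma(t))-u_i(\gamma(0))|^2d\mu_i\le\frac{t^2}n\int|\nabla u_i|^2.$$
Approximating $u$ in $L^2$ by continuous functions, we obtain
$$\int|u(\gamma(t))-u(\gamma(0))|^2d\pi\le t^2\mathcal E/n.$$
Hence, for each smooth vector field $W$ on $M$,
$$\int u\operatorname{div}W=n\int u\,\mathcal X\langle W,v\rangle\,d\pi=-n\lim_{t\to0}\int\frac{u(\gamma(t))-u(\gamma(0))}t\langle W,v\rangle\,d\pi\le\sqrt{\mathcal E}\,\|W\|_{L^2}.$$
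This proves (1).

(2) Cover $M$ by small convex balls. Extend the restriction of $f$ to each ball to a function $f_\alpha$ on $Z$ with the same Lipschitz constant. Let $\rho_\alpha$ be a subordinate Lipschitz partition of unity on a neighborhood of $M$ in $Z$.

On $M_i$, the differences $f_\alpha-f_\beta$ tend to zero on the overlaps of the supports. Therefore $\nabla\sum\rho_\alpha f_\alpha=\sum\rho_\alpha\nabla f_\alpha+o(1)$. Now shrink the balls, take a diagonal sequence, and mollify. ∎

*Proof of Theorem 1.3(1).* By Theorem 1.1 and Proposition 6.2, the Dirichlet energies $\Gamma$-converge with respect to strong $L^2$-convergence. By Proposition 6.1, they are asymptotically compact. Convergence of the eigenvalues then follows from the min–max principle; see [KS]. ∎

### 6.2. Proof of Theorem 1.3(2)

Take the product with a closed surface of scalar curvature $-\kappa$, and with a circle if necessary. We may then assume that $\kappa=0$ and that $n$ is even. Suppose that $\operatorname{Scal}_M(x)=-8a<0$ at some point $x$. Let $y=(y^1,\dots,y^n)$ be normal coordinates at $x$, and let $x_i\to x$.

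**Step 1.** *A positive Schrödinger operator on $M$.*

For $\tau>0$ put
$$P=\frac{|y|^2}{\tau^2}-\frac{n+\sum_k|\nabla y^k|^2}{2\tau},\qquad\psi=\exp\Big(-\frac{|y|^2}{2\tau}+\frac18\operatorname{Ric}_x(y,y)+\frac a{4n}|y|^2\Big).$$
We have the expansions
$$\sum_k|\nabla y^k|^2=n+\tfrac13\operatorname{Ric}_x(y,y)+O(|y|^3),\qquad\Delta\tfrac{|y|^2}2=n-\tfrac13\operatorname{Ric}_x(y,y)+O(|y|^3).$$
They give, with error terms independent of $\tau$,
$$\frac{(-\Delta+P)\psi}\psi=\frac1\tau\Big(\frac an|y|^2+O(|y|^3)\Big)+\frac{3a}2+O(|y|).$$
So there is $\rho\in(0,\iota/8)$, independent of $\tau$, such that $(-\Delta+P)\psi\ge a\psi$ on $B_{4\rho}(x)$. Hence
$$\int|\nabla v|^2+Pv^2\ge a\int v^2\qquad\text{for }v\in W^{1,2}_0(B_{4\rho}(x)).\tag{6.1}$$

**Step 2.** *A Dirac operator on $M_i$.*

Write $B_s=B_s(x_i)$. Proposition 6.2(2), applied to the coordinates $y^k$, gives smooth maps $F_i:B_{4\rho}\to\mathbb R^n$. By Lemma 2.1, $F_i\circ h_i\to y$. So $\Theta=F_i/|F_i|$ has nonzero degree on $\partial B_{3\rho}$.

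Identify $B_{3\rho}$ with a ball in $\mathbb R^n$. Extend the metric to be Euclidean near infinity, and extend $\Theta$ to a sphere-valued map that is radially constant near infinity.

Define $\Psi=F_i/\tau$ on $B_{2\rho}$ and $\Psi=h\Theta$ outside. Here $1/h$ passes from $\tau/|F_i|$ to a constant $1/H$ across $B_{3\rho}\setminus B_{2\rho}$, by means of a cutoff function. Put
$$P_i=|\Psi|^2-\|d\Psi\|_1+\tfrac14\operatorname{Scal},$$
where $\|\cdot\|_1$ is the trace norm.

For large $H$ we have $|\nabla(1/h)|\le C\tau/\rho^2$ on this annulus. Also $\|dF_i\|_1\le\frac12(n+|dF_i|^2)$. Take $\tau$ small, then $i$ large, and then $H$ large. We obtain
$$P_i\ge P-o(1)\ge-C/\tau\ \text{ on }B_{2\rho},\qquad P_i\ge\rho^2/(8\tau^2)\ \text{ outside }B_\rho,\tag{6.2}$$
where $P$ has been extended continuously to $Z$.

Twist the spinor bundle by the constant spinor module of the target $\mathbb R^n$. Let $\mathcal D$ be the Dirac operator plus the self-adjoint Clifford action of $\Psi$ on the second factor. By the Fedosov–Hörmander index theorem [H], $\mathcal D$ is Fredholm, and its graded index is $\pm\deg\Theta\ne0$.

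The Lichnerowicz formula gives $\mathcal D^2=\nabla^*\nabla+\mathcal R$, with $\mathcal R\ge P_i$ pointwise. Let $u$ be the norm of a nonzero $L^2$-element of $\ker\mathcal D$. By Kato's inequality, $u\in W^{1,2}$ and $\Delta u\ge P_iu$ weakly.

**Step 3.** *Conclusion.*

Testing with $u$ gives $\int P_iu^2\le0$. By (6.2),
$$\int_{\mathbb R^n\setminus B_\rho}u^2\le C_\rho\,\tau\int_{B_\rho}u^2.$$
Let $\chi$ be a cutoff function equal to $1$ on $B_\rho$ and supported in $B_{2\rho}$. Testing with $\chi^2u$ gives
$$\int|\nabla(\chi u)|^2+P_i(\chi u)^2\le\int|\nabla\chi|^2u^2\le C'_\rho\,\tau\int(\chi u)^2.$$

Fix $\tau$ with $C'_\rho\tau\le a/2$. The functions $\chi u/\|\chi u\|_{L^2}$ are bounded in $W^{1,2}(M_i)$. By Propositions 6.1 and 6.2, a subsequence converges to a function $v$ supported in $\bar B_{2\rho}(x)$, with
$$\int v^2=1,\qquad\int|\nabla v|^2+Pv^2\le a/2.$$
This contradicts (6.1). ∎
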